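\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, mathtools, enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{clm}[thm]{Claim}
\newtheorem{setup}[thm]{Setup}
\newtheorem*{rem-plain}{Remark}
\numberwithin{equation}{thm}

\setlist[enumerate]{label=(\thethm.\arabic*), itemsep=1ex}
\setlist[itemize]{leftmargin=*, itemsep=1ex, label=$\circ$}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bB}{\mathbb B}
\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cDc}{\check{\mathcal D}}
\newcommand{\cT}{\mathcal T}
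\newcommand{\cX}{\mathcal X}
\newcommand{\sA}{\mathscr A}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sK}{\mathscr K}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sN}{\mathscr N}
\newcommand{\sO}{\mathscr O}
\newcommand{\sR}{\mathscr R}
\newcommand{\sV}{\mathscr V}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frk}{\mathfrak k}
\newcommand{\frm}{\mathfrak m}
\newcommand{\fru}{\mathfrak u}
\newcommand{\HH}{\mathrm H}
\newcommand{\sEnd}{\mathscr E\!nd}
\newcommand{\defn}{\coloneqq}
\newcommand{\lto}{\longrightarrow}
\renewcommand{\theta}{\vartheta}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\title[Uniformization in characteristic $p$]{Uniformizing Hodge bundles, slope zero tensors and locally symmetric varieties in characteristic $p$}
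\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove analogues in characteristic $p$ of the uniformization theorems of Yau and Simpson, for all $p$ above a bound that depends only on the dimension.
Let $X$ be a smooth projective variety with ample canonical divisor that lifts modulo $p^2$.
Suppose that $X$ carries a semistable uniformizing system of Hodge bundles for a bounded symmetric domain $\cD$, satisfying Simpson's Chern class equality.
Then $X$ lifts uniquely to the Witt vectors, and the generic fibre is a quotient of $\cD$.
Only three irreducible domains, all of dimension at most three, are excluded as factors of $\cD$.
For varieties with stable tangent bundle, this characterizes the good reductions of ball quotients by the Miyaoka--Yau equality, and those of quotients of tube domains by a slope zero tensor and one Chern number.
The main step is a Calabi--Vesentini vanishing theorem in characteristic~$p$.
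\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Among complex projective manifolds $X$ with ample canonical divisor, the quotients of a bounded symmetric domain $\cD$ can be recognized by purely algebraic conditions.
\begin{itemize}
\item For the unit ball, the condition is equality in the Miyaoka--Yau inequality~\cite{Yau77}.
\item For arbitrary $\cD$, it is the existence of a \emph{uniformizing system of Hodge bundles} satisfying a Chern class equality~\cite{Sim88, Pat23}.
\item Quotients of tube domains are detected by a \emph{slope zero tensor}~\cite{CDS13}.
\end{itemize}
Graf and Patel~\cite{GP25} have recently shown how to pass directly between the Hodge-theoretic and the tensorial conditions, even in the presence of klt singularities.

These conditions make sense over any field, whereas the proofs rely on K\"ahler--Einstein or Hermite--Einstein metrics.
This raises the question of whether a variety in characteristic $p$ that satisfies them must come from a quotient of $\cD$.
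Some extra hypothesis is to be expected, since for instance there are non-rigid surfaces with $c_1^2 = 3c_2$ in characteristic two~\cite{Eke88}.
We make the usual one, that $X$ lifts modulo~$p^2$.

For curves there is such a theory, due to Mochizuki~\cite{Moc96} and Lan--Sheng--Yang--Zuo~\cite{LSYZ19}, and Xia~\cite{Xia13} has characterized the reductions of certain Shimura curves.
Curves always lift to characteristic zero, so the task there is to select the right lifting.
In higher dimension, Langer~\cite{Lan15} has proved Bogomolov's inequality for Higgs sheaves, and the Miyaoka--Yau inequality for surfaces, on varieties that lift modulo $p^2$.
We know of no earlier uniformization theorem for the case of equality.
The difficulty is that $X$ need not, a priori, lift even modulo $p^3$.

In this article we answer the question under a semistability assumption.
Throughout, $k$ is an algebraically closed field of characteristic $p > 0$, with Witt ring~$W$ and $W_2 = W/p^2$.
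We call the disc $\bB^1$, the ball $\bB^2$ and the Siegel upper half space of genus two the \emph{small} domains.
They are the irreducible domains whose complexified Lie algebra $\frg$ has rank at most two.

\begin{thm}[Uniformization] \label{main}
For every $n$ there is a number $p_0(n)$ with the following property.
Let $\cD$ be an $n$-dimensional bounded symmetric domain without small factors.
Let $X$ be a smooth projective variety in characteristic $p > p_0(n)$ which lifts to $W_2$ and has $K_X$ ample.
Suppose that $X$ carries a uniformizing system of Hodge bundles $(P, \theta)$ for $\cD$ whose adjoint Higgs bundle $P(\frg)$ is semistable, with
\[ c_2 \big( P(\frg) \big) \cdot K_X^{n-2} = 0. \]
Then $X$ has a smooth projective lifting to $W$, unique up to unique isomorphism, and the geometric generic fibre of this lifting is uniformized by $\cD$.
\end{thm}

The bound does not depend on the volume $K_X^n$, which is unbounded among the quotients of $\cD$.
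The theorem therefore cannot be obtained by spreading out from characteristic zero.
The Higgs bundle is semistable as soon as $\cT_X$ is, and $\cT_X$ is automatically stable if $X$ has Picard number one (Lemma~\ref{stability}).

Let us call $X$ a \emph{good reduction of a quotient of $\cD$} if it is the special fibre of a smooth projective $W$-scheme whose geometric generic fibre is uniformized by $\cD$.
In the next three theorems, $X$ is an $n$-dimensional smooth projective variety in characteristic $p > p_0(n)$ with $K_X$ ample.

\begin{thm}[cf.~\cite{Yau77}] \label{ball}
Let $n \ge 3$.
If $\rho(X) = 1$ or $\cT_X$ is semistable, these two conditions are equivalent:
\begin{enumerate}
\item\label{ball.1} $X$ is a good reduction of a quotient of $\bB^n$.
\item\label{ball.2} $X$ lifts to $W_2$ and $\big( 2(n+1) c_2(X) - n c_1(X)^2 \big) \cdot K_X^{n-2} = 0$.
\end{enumerate}
\end{thm}

\begin{thm}[cf.~\cite{Sim88, Pat23}] \label{general}
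Let $\cD$ be an $n$-dimensional bounded symmetric domain without small factors.
If $\rho(X) = 1$ or $\cT_X$ is stable, these two conditions are equivalent:
\begin{enumerate}
\item\label{general.1} $X$ is a good reduction of a quotient of $\cD$.
\item\label{general.2} $X$ lifts to $W_2$ and carries a uniformizing system of Hodge bundles $(P, \theta)$ for $\cD$ with $c_2(P(\frg)) \cdot K_X^{n-2} = 0$.
\end{enumerate}
\end{thm}

\begin{thm}[cf.~\cite{CDS13, GP25}] \label{tube}
Let $\cD$ be an irreducible domain of tube type of dimension $n \ge 4$, with compact dual $\cDc$.
If $\rho(X) = 1$ or $\cT_X$ is stable, these two conditions are equivalent:
\begin{enumerate}
\item $X$ is a good reduction of a quotient of $\cD$.
\item\label{tube.2} $X$ lifts to $W_2$, it carries a slope zero tensor of type $\cD$ (Definition~\ref{def tensor}), and the ratio $c_2 c_1^{n-2} / c_1^n$ is the same for $X$ as for $\cDc$.
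\end{enumerate}
\end{thm}

\subsection*{Rigidity in characteristic $p$}

The lifting in Theorem~\ref{main} exists because the obstruction space vanishes.
Over $\C$, the corresponding vanishing is a theorem of Calabi and Vesentini~\cite{CV60}, proved by a curvature computation.

\begin{thm}[Vanishing] \label{vanishing}
Let $X$ be as in Theorem~\ref{main}, but assume only that no factor of $\cD$ is a disc.
Then
\[ \HH^0(X, \cT_X) = \HH^1(X, \cT_X) = 0. \]
If $\cD$ has no small factors, then also $\HH^2(X, \cT_X) = 0$.
\end{thm}

\begin{cor} \label{rigidity}
Let $\cD$ be irreducible of dimension $n \ge 2$, and let $p > p_0(n)$.
Let $\cX$ be a smooth projective $W$-scheme whose geometric generic fibre is uniformized by $\cD$ and has $b_2 = 1$.
Then for every smooth projective $W$-scheme $\cX'$, each isomorphism $\cX_k \cong \cX'_k$ lifts uniquely to an isomorphism $\cX \cong \cX'$.
\end{cor}

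The condition $b_2 = 1$ always holds if $\cD$ has rank at least three~\cite[Ch.~VII]{BW00}.

The closest earlier results are the Kodaira-type vanishing theorems of Lan--Suh~\cite{LS12} for PEL Shimura varieties and of Arapura~\cite{Ara19} for semistable Higgs bundles.
For the ball, $\cT_X$ is a direct summand of the Higgs complex of $\sO_X \oplus \cT_X$, whose determinant is anti-ample, and so this case is close to their results.
For irreducible domains of higher rank we see no such description of $\cT_X$.
We use instead the extension
\[ 0 \lto F^* \cT_X \lto \sM \lto \sO_X \lto 0 \]
whose class is the obstruction to lifting the Frobenius morphism $F$ modulo $p^2$.

\begin{thm}[Frobenius liftings] \label{key intro}
In the situation of Theorem~\ref{main}, let $\cD$ be irreducible.
Then for every vector bundle $\sF$ on $X$,
\[ \HH^a(X, \sF \otimes F^{e*} \sM) = 0 \quad \text{for $a \le 2$ and $e \gg 0$.} \]
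\end{thm}

\begin{rem-plain}
We have not computed $p_0(n)$, and we treat only smooth varieties.
Over~$\C$ the semistability of $\cT_X$ follows from Yau's theorem, and we do not know whether it can be dropped in characteristic $p$.
We also leave open whether $X$ lifts when $\cD$ is $\bB^2$ or the Siegel space of genus two.
For $\bB^2$, Riemann--Roch gives $\HH^2(X, \cT_X) \ne 0$.
\end{rem-plain}

\subsection*{Sketch of proof}

Assume for simplicity that $\cD$ is irreducible.
\begin{enumerate}[label=(\arabic*), leftmargin=*]
\item The lifting modulo $p^2$ produces a $\cDc$-bundle over $X$ with a section, which replaces the period map.
The bundle $\sM$ is the pull-back along this section of a homogeneous bundle on $\cDc$.
We show that the Frobenius pull-back of this homogeneous bundle has no cohomology in degrees $\le 2$, even after a bounded ample twist.
\item Using Higgs--de Rham sequences, we bound the instability of the $\cDc$-bundle on every curve by a multiple of $K_X$ that is independent of $X$ and $p$.
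\item The section pulls back $-K_{\cDc}$ to $pK_X$.
For large $p$ this outweighs the instability, and a resolution of the diagonal transfers the vanishing from $\cDc$ to~$X$.
This gives Theorem~\ref{key intro}.
\item The theorem of Deligne--Illusie now yields
\[ h^2(\cT_X) + h^1(\Omega_X^1 \otimes \cT_X) + h^0(\Omega_X^2 \otimes \cT_X) \le h^1(\sO_X) + h^0(\Omega_X^1). \]
The identity of $\cT_X$ already accounts for the whole right-hand side.
\item Hence neither $X$ nor its uniformizing system is obstructed.
Both lift to $W$, where Simpson's criterion applies.
\end{enumerate}

\section{Preliminaries}

We fix a bounded symmetric domain $\cD$ of dimension $n$.
The phrase \emph{$p$ is large} means that $p$ exceeds a bound depending only on $\cD$ and on any further parameters that are named.
There are finitely many domains of each dimension, so such bounds combine to give $p_0(n)$.
Stability always means slope stability with respect to $K_X$.
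If $R$ is a principal bundle and $V$ is a module for its structure group, $R(V)$ denotes the associated vector bundle.

\subsection{Groups and uniformizing systems of Hodge bundles}

Let $G = \prod_i G_i$ be the adjoint Chevalley group scheme whose Lie algebra $\frg$ becomes, over $\C$, the complexified Lie algebra of $\Aut(\cD)$.
As in~\cite{Jan03}, we fix a maximal torus and a Borel subgroup $B$ whose roots are the negative ones.
Each simple factor $G_i$ has a distinguished simple root $\alpha_i$, which is long and has coefficient one in the highest root.
Let $h_i \in \frg$ be given by the corresponding fundamental coweight.
The sum of these coweights is a cocharacter $\mu$, and it defines the Hodge decomposition
\[ \frg = \frg^{-1,1} \oplus \frg^{0,0} \oplus \frg^{1,-1}. \]
We write $\fru = \bigoplus_i \fru_i$ for $\frg^{-1,1}$ and $\frk$ for $\frg^{0,0}$.

Let $K \subset \Aut(G)$ be the stabilizer of $\mu$.
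Over $\C$, this is the complexification of the isotropy group of a point of $\cD$.
Its identity component $K^\circ$ is a Levi factor of a parabolic subgroup $Q = K^\circ \ltimes U \supset B$, where $U = \exp(\fru)$ is a vector group.
The compact dual is $\cDc = G/Q$.
We write $\sL(V)$ for the homogeneous bundle attached to a module $V$ over $Q$ or $B$.
Then $\sL(\fru) = \Omega^1_{\cDc}$, and we set
\[ \chi \defn (\det \fru)^{-1}, \qquad \sO_{\cDc}(1) \defn \sL(\chi) = K_{\cDc}^{-1}. \]

The following statements are classical in characteristic zero, and they spread out to $\Z[1/N]$ for some $N$ depending on $\cD$.
All our schemes will be over this ring.

\begin{fct} \label{spread}
After inverting $N$, the following hold.
\begin{enumerate}
\item The Killing form $\kappa$ of $\frg$ is non-degenerate, and each $\fru_i$ is a simple $K^\circ$-module over every field.
\item\label{spread.2} The map $K \to \GL(\fru)$ is a closed immersion, and $\frk$ has a $K$-invariant complement in $\mathfrak{gl}(\fru)$.
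\item The affine scheme $\GL(\fru)/K$ is a closed orbit in a representation $\Sigma$ of $\GL(\fru)$ on which the scalars act trivially.
\end{enumerate}
\end{fct}

\begin{dfn}[cf.~\cite{Sim88}]
A \emph{uniformizing system of Hodge bundles for $\cD$} on a smooth scheme $X$ is a principal $K$-bundle $P$ with an isomorphism $\theta \colon \cT_X \to P(\fru)$.
The Lie bracket makes
\[ P(\frg) = \cT_X \oplus P(\frk) \oplus \Omega_X^1 \]
into a graded Higgs bundle.
If $X$ is projective with $K_X$ ample, we call $(P, \theta)$ \emph{admissible} if this Higgs bundle is semistable and $c_2(P(\frg)) \cdot K_X^{n-2} = 0$.
\end{dfn}

A uniformizing system is thus a section of $\mathrm{Fr}(X)/K$, where $\mathrm{Fr}(X)$ is the frame bundle.
This quotient is a closed subscheme of the vector bundle $\Sigma(\cT_X) \defn \mathrm{Fr}(X)(\Sigma)$.

\begin{dfn} \label{def tensor}
Let $\cD$ be irreducible of tube type, and define $\psi_\cD \in \Sym^{2n}(\fru^*) \otimes (\det \fru)^2$ by
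\[ \psi_\cD(x) \defn \det \big( \ad(x)^2 \colon \frg^{1,-1} \to \frg^{-1,1} \big). \]
A \emph{slope zero tensor of type $\cD$} on $X$ is a section of $\Sym^{2n}(\Omega_X^1)(-2K_X)$ whose value at each closed point $x$ corresponds to $\psi_\cD$ under some isomorphism $T_x X \cong \fru$.
\end{dfn}

A smooth projective variety $Y$ over an algebraically closed field of characteristic zero has a model $Y_0$ over a countable algebraically closed subfield.
We say that $Y$ is \emph{uniformized by $\cD$} if $Y_0(\C)$ has universal cover $\cD$ for some such model and some embedding of the subfield into $\C$.

\begin{fct}[{\cite[\S 9]{Sim88}, \cite[Thm.~1.1]{Pat23}}] \label{simpson}
Let $Y$ be as above, with $K_Y$ ample.
Then $Y$ is uniformized by $\cD$ if and only if it carries a uniformizing system $(P, \theta)$ for~$\cD$ with $c_2(P(\frg)) \cdot K_Y^{n-2} = 0$.
\end{fct}

The references work over $\C$.
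The general case follows because the uniformizing systems on $Y_0$ form a closed subscheme of $\HH^0(Y_0, \Sigma(\cT_{Y_0}))$, on which the Chern number is locally constant.
In particular, the choice of embedding is immaterial.

\subsection{Varieties that lift modulo \texorpdfstring{$p^2$}{p2}}

In this subsection, $X$ is an $n$-dimensional smooth projective variety over $k$ with $K_X$ ample and a fixed lifting to $W_2$.
We assume $p > n$ and write $F$ for the absolute Frobenius.
For a vector bundle $\sE$, set
\[ s_d(\sE) \defn \sum_{a + b = d} h^a(X, \Omega_X^b \otimes \sE). \]

\begin{fct}[{\cite[\S 2]{DI87}}] \label{DI}
We have $s_d(\sE) \le s_d(F^* \sE)$ for all $d$.
If $H$ is an ample line bundle, then $s_d(H^{-1}) = 0$ for $d < n$.
\end{fct}

Indeed, $F_* \Omega_X^\bullet$ decomposes, so $s_d(\sE)$ is the dimension of the $d$-th hypercohomology of $F_* \Omega_X^\bullet \otimes \sE$.
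The latter is the abutment of a spectral sequence with terms $\HH^a(\Omega_X^b \otimes F^* \sE)$.

\begin{cons}[Inverse Cartier transform, \cite{OV07, LSZ15}] \label{cartier}
Choose liftings of $F$ on an affine open cover of the lifting of $X$.
Their differences, divided by $p$, form a \v Cech cocycle $(\xi_{ab})$ with values in $F^* \cT_X$.
Let $(\sE, \theta)$ be a graded Higgs bundle of rank at most $p$, so that $F^* \cT_X$ acts on $F^* \sE$ by commuting nilpotent operators.
The vector bundle $C^{-1}(\sE)$ is obtained by gluing the restrictions of $F^* \sE$ along the automorphisms $\exp(\xi_{ab})$.
\end{cons}

We will use the Higgs--de Rham sequences of Lan--Sheng--Zuo~\cite{LSZ19} in the following form, which is due to Langer.

\begin{fct}[{\cite[\S 1.1 and Thm.~2.2]{Lan22}}] \label{flow}
Let $\sE_0$ be a semistable graded Higgs bundle of rank at most $p$, with $c_1(\sE_0) = 0$ rationally and $c_2(\sE_0) \cdot K_X^{n-2} = 0$.
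Then there are graded Higgs bundles $\sE_1, \sE_2, \dots$ such that each $\sE_{j+1}$ is the associated graded of a filtration of $C^{-1}(\sE_j)$ by subbundles, and such that the family $\{ \sE_j \}$ is bounded.
\end{fct}

In detail, \cite[\S 1.1]{Lan22} provides a sequence of semistable graded Higgs sheaves.
By~\cite[Thm.~2.2]{Lan22} and induction, they are locally free with vanishing rational Chern classes.
The boundedness theorem of~\cite[\S 1.1]{Lan22} then applies.

\begin{lem} \label{stability}
Let $X$ be as above.
\begin{enumerate}
\item If $\rho(X) = 1$, then $\cT_X$ is stable.
\item If $\cT_X$ is semistable and $p$ is large, then the Higgs bundle $P(\frg)$ is semistable for every uniformizing system $(P, \theta)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\rho(X) = 1$, a subsheaf of $\Omega_X^1$ of rank $d < n$ and positive degree has ample determinant $H$.
Then $\HH^0(\Omega_X^d \otimes H^{-1}) \ne 0$, contradicting Fact~\ref{DI}.

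For the second statement, recall that the tensor product of two semistable bundles is semistable if their ranks add up to at most $p + 1$~\cite{IMP03, SW21}.
So $\sEnd(\cT_X)$ and its direct summand $P(\frk)$ are semistable of degree zero.
The maximal destabilizing Higgs subsheaf is unique, hence graded.
It is therefore enough to consider a $\theta$-invariant subsheaf $\sN^{-1} \oplus \sN^0 \oplus \sN^1$.
Its degree is at most $(\rk \sN^1 - \rk \sN^{-1}) K_X^n / n$.

To see that $\rk \sN^1 \le \rk \sN^{-1}$, we work in $\frg$ at the geometric generic point.
Suppose that some $y \in \sN^1$ has a nonzero component in the $i$-th simple factor.
If $x$ lies in the $K^\circ$-orbit of a long root vector of $\fru_i$, then $[x, [x, y]] \in \sN^{-1}$ is a nonzero constant times $\kappa(x, y) x$.
This orbit is irreducible and spans $\fru_i$.
So its open subset $\{ \kappa(x, y) \ne 0 \}$ is nonempty and still spans $\fru_i$.
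Thus $\fru_i \subset \sN^{-1}$ for every factor to which $\sN^1$ projects non-trivially, and the inequality follows.
\end{proof}

\subsection{Frobenius amplitude}

We need Arapura's notion~\cite{Ara04} for complexes.

\begin{dfn}
Let $\sC$ be a bounded complex of coherent sheaves on a smooth projective variety $X$.
We write $\phi(\sC) \le t$ if for every vector bundle $\sF$ we have $\HH^a(X, \sF \otimes F^{e*} \sC) = 0$ for $a > t$ and $e \gg 0$.
\end{dfn}

Every sheaf has $\phi \le \dim X$.
Since $F^*$ is exact, we have $\phi(\sC) \le \max_b \big( b + \phi(\mathscr H^b \sC) \big)$, the maximum being over the nonzero cohomology sheaves.
For a distinguished triangle $\sC' \to \sC \to \sC'' \to \sC'[1]$, we have $\phi(\sC'') \le \max \big( \phi(\sC), \phi(\sC') - 1 \big)$.

\section{Cohomology of the compact dual} \label{sec dual}

From now on, no factor of $\cD$ is a disc.
We set
\[ \ell \defn \min \big( 3, \min\nolimits_i \rk G_i \big) \in \{ 2, 3 \}, \]
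so that $\ell = 3$ exactly when $\cD$ has no small factors.
Consider the $Q$-submodules
\[ \frm_i \defn \fru_i \oplus k h_i \subset \frg. \]
Here $K^\circ$ fixes $h_i$, and $\exp(x) h_i = h_i + x_i$ for $x = \sum x_i \in \fru$.
The $e$-th Frobenius twist of a module $V$ is denoted by $V^{(e)}$.
The induced and the simple module of highest weight $\lambda$ are denoted by $\nabla(\lambda)$ and $L(\lambda)$, and $\rho$ is the half sum of the positive roots.

\begin{prp} \label{dual}
Let $m \ge 0$, and let $p$ be large depending on $m$.
Then
\[ \HH^a \big( \cDc, \sL(\frm_i^{(1)})(m) \big) = 0 \quad \text{for all $a < \ell$ and all $i$.} \]
\end{prp}

By Kempf's vanishing theorem and the K\"unneth formula, we may assume that $G$ is simple, and we drop the index $i$.
In this section we replace $G$ by its simply connected cover.
Let $\omega$ be the fundamental weight belonging to $\alpha$.
As $\chi$ is a positive multiple of $\omega$, it is enough to treat $\frm^{(1)} \otimes m\omega$.
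By Kempf's theorem again, we may compute on $G/B$, and we abbreviate $\HH^a(V) \defn \HH^a(G/B, \sL(V))$.
We begin with an estimate of a standard kind.

\begin{lem} \label{negative}
Write a weight $\lambda$ as a rational combination of the simple roots, and let $d(\lambda)$ be the number of negative coefficients.
Then $\HH^a(\lambda) = 0$ for $a < d(\lambda)$.
\end{lem}

\begin{proof}
We use induction on $a$.
Since $d(\lambda) > 0$, the weight $\lambda$ is not dominant, which settles $a = 0$.
Choose a simple root $\gamma$ with $\langle \lambda, \gamma^\vee \rangle < 0$, and push forward along the corresponding $\bP^1$-fibration.
This gives $\HH^a(\lambda) = \HH^{a-1}(V)$ for a $B$-module $V$ whose weights $\lambda'$ lie in $\lambda + \Z\gamma$.
They satisfy $d(\lambda') \ge d(\lambda) - 1 > a - 1$, so the induction hypothesis applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dual}]
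Choose a simple root $\alpha'$ adjacent to $\alpha$, and set $I \defn \{ \alpha, \alpha' \}$.
Let $Q_I \supset B$ be the corresponding parabolic subgroup.
The derived group $G_I$ of its Levi factor is $\mathrm{SL}_3$ or $\mathrm{Spin}_5$.
Let $\frm' \subset \frm$ be the sum of those root spaces whose roots are not in the span of $I$.
It is stable under $Q \cap Q_I$, and we set $\overline\frm \defn \frm / \frm'$.

\begin{clm} \label{far roots}
We have $\HH^a(\frm'^{(1)} \otimes m\omega) = 0$ for $a \le 2$.
\end{clm}

\begin{proof}
The weights of this module are $m\omega - p\beta$, where $\beta$ is a positive root whose support contains $\alpha$ and is not contained in $I$.
If the support has at least three elements, Lemma~\ref{negative} applies for large $p$.
Otherwise $\alpha$ has a second neighbour $\alpha''$.
This happens only in type $A$, so $\beta = \alpha + \alpha''$.
The weight then pairs to $m - p$ with $\alpha^\vee$ and to $-p$ with $\alpha''^\vee$.
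By Kempf's theorem and Serre duality, its line bundle has cohomology only in degree three on the fibres of $G/B \to G/Q_{\{ \alpha, \alpha'' \}}$.
\end{proof}

It remains to treat $\overline\frm^{(1)} \otimes m\omega$, which we push forward to $G/Q_I$.
The direct images are given by the $Q_I$-modules
\[ N^a \defn \HH^a \big( Z, F^* \sL(\overline\frm) \otimes \sO_Z(m) \big), \qquad Z \defn G_I / (Q \cap G_I). \]
Here $Z$ is $\bP^2$ or a smooth quadric threefold, and $\sO_Z(1) = \sL(\omega)$ is its hyperplane bundle.
As a module over $Q \cap G_I$, the quotient $\overline\frm$ is the analogue of $\frm$ for $G_I$.

\begin{clm} \label{rank two}
For large $p$ we have $N^0 = N^1 = 0$.
Given a finite set $\Lambda$ of dominant weights of $G_I$, if $p$ is large depending also on $\Lambda$, then $N^2$ has no simple $G_I$-submodule with highest weight in $\Lambda$.
\end{clm}

\begin{proof}
Suppose first that $G_I = \mathrm{SL}(V)$ with $\dim V = 3$, and let $V' \subset V$ be the plane fixed by $Q \cap G_I$.
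Then $\overline\frm \cong \Hom(V/V', V)$, so $\sL(\overline\frm) = V \otimes \sO_Z(-1)$.
Hence $N^0 = N^1 = 0$ and
\[ N^2 = V^{(1)} \otimes (\Sym^{p-m-3} V)^*. \]
The second factor is simple with restricted highest weight.
So $N^2$ is simple by Steinberg's tensor product theorem~\cite[II.3.17]{Jan03}.
Its dimension tends to infinity with $p$, and the claim follows.

Now let $G_I = \mathrm{Spin}(V)$ with $\dim V = 5$, and let $V' \subset V$ be the fixed isotropic line.
Then $\overline\frm \cong V' \wedge V \subset \bigwedge^2 V$, which gives an exact sequence
\[ 0 \lto \sO_Z(-2) \lto V \otimes \sO_Z(-1) \lto \sL(\overline\frm) \lto 0. \]
Line bundles on $Z$ have no cohomology in degrees one and two.
Hence $N^0 = N^1 = 0$ and
\[ N^2 \subset \HH^3 \big( Z, \sO_Z(m - 2p) \big) = \nabla(d\omega)^*, \qquad d \defn 2p - m - 3. \]
Simple $G_I$-modules are self-dual, so we must rule out a surjection $\nabla(d\omega) \to L(\lambda)$ with $\lambda \in \Lambda$.

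In the usual coordinates, $\omega = (1, 0)$, $\rho = (\frac32, \frac12)$ and the root lattice is $\Z^2$.
By the linkage principle~\cite[II.6.13]{Jan03}, $\lambda + \rho$ is congruent modulo $p\Z^2$ to a Weyl conjugate of $d\omega + \rho = (2p - m - \frac32, \frac12)$.
For large $p$ this forces $\lambda = m\omega$.

Write the quadric as $x_1 y_1 + x_2 y_2 + z^2 = 0$, with $x_1$ of weight $\omega$.
Then $\nabla(d\omega)$ is the degree $d$ part of its homogeneous coordinate ring.
Let $\sigma \in \mathrm{SO}(V)$ fix $x_1$ and $y_1$, exchange $x_2$ and $y_2$, and send $z$ to $-z$.
The weight space of weight $m\omega$ in $\nabla(d\omega)$ is spanned by the monomials
\[ x_1^m (x_1 y_1)^a (x_2 y_2)^b z^c \quad \text{with} \quad c = 2p - 2m - 3 - 2a - 2b. \]
Since $c$ is odd, $\sigma$ acts on it by $-1$.
But $\sigma$ fixes the highest weight vector $x_1^m$ of $L(m\omega) \subset \nabla(m\omega)$.
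So there is no such surjection.
\end{proof}

Claims~\ref{far roots} and~\ref{rank two} give the vanishing for $a \le 1$.
For $a = 2$ we have $\rk G \ge 3$, and by the Leray spectral sequence we need to show that $\HH^0(G/Q_I, \sL(N^2)) = 0$.

If this space is nonzero, it contains a simple $G$-module $L(\lambda)$.
Frobenius reciprocity gives a nonzero $Q_I$-linear map $L(\lambda) \to N^2$.
The highest weight vector generates $L(\lambda)$ under $B$, so its image is nonzero.
The weights of $N^2$ lie in $m\omega + \Z I$, hence so does $\lambda$.

A nonzero element of the dominant cone has positive coefficients at all simple roots, and $I$ is a proper subset of these.
So the dominant cone meets the real span of $I$ only in zero.
Therefore $m\omega + \Z I$ contains only finitely many dominant weights, and this finite set does not depend on $p$.
The image of $L(\lambda)$ thus contains a simple $G_I$-module with highest weight in a finite set independent of $p$.
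This contradicts Claim~\ref{rank two}.
\end{proof}

\section{Instability along curves} \label{sec curves}

\begin{setup} \label{setup}
Let $p$ be large.
Let $X$ be a smooth projective variety over $k$ with $K_X$ ample, a lifting to $W_2$, and an admissible uniformizing system $(P, \theta)$ for $\cD$.
We assume that $P$ is reduced to the identity component $K^\circ$.
Then $\cT_X = \bigoplus_i \cT_i$, where $\cT_i \defn P(\fru_i)$.
\end{setup}

\begin{cons} \label{torsor}
The cocycle $(\xi_{ab})$ of Construction~\ref{cartier} takes values in $(F^* P)(\fru)$.
Since $U$ is abelian, $\exp(\xi_{ab})$ is a cocycle of automorphisms of $F^* P \times_{K^\circ} Q$.
Regluing along it gives a principal $Q$-bundle $R$ on $X$.
If $U$ acts trivially on a $Q$-module $V$, then $R(V) = (F^* P)(V)$.
By construction,
\[ R(\frg) = C^{-1} \big( P(\frg) \big) \qquad \text{and} \qquad R(\chi) = K_X^p. \]
The bundles $\sM_i \defn R(\frm_i)$ fit into exact sequences
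\begin{equation} \label{M sequence}
0 \lto F^* \cT_i \lto \sM_i \lto \sO_X \lto 0,
\end{equation}
whose classes are the components of $(\xi_{ab})$.
We set $R_G \defn R \times_Q G$.
\end{cons}

Hodge bundles are semipositive on curves that lift suitably modulo $p^2$~\cite{Lan22}, but not on all curves.
On Siegel varieties, positivity can be restored by a twist~\cite{Ale25}.
The next result is a statement of this kind which needs no family of abelian varieties.

\begin{prp} \label{nef}
In Setup~\ref{setup}, the bundle $R(\frg) \otimes K_X^{2r}$ is nef, where $r \defn \dim \frg$.
\end{prp}

\begin{proof}
By a \emph{curve} we mean a non-constant, possibly inseparable morphism $f \colon C \to X$ from a smooth projective curve.
For a vector bundle $\sE$ on $X$, set
\[ \delta(\sE) \defn \sup \frac{\deg \sN}{\deg f^* K_X}, \]
the supremum being over all curves $f$ and all invertible subsheaves $\sN \subset f^* \sE$.
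Thus $\delta(\sE) \le t$ if and only if the twist of $\sE^*$ by $tK_X$ is nef.
In particular, $\delta$ is bounded above on any bounded family.
Tensor products of nef bundles are nef~\cite{Bar71}, so $\delta$ is subadditive on tensor products.
We set $\tau \defn \delta(\Omega_X^1)$, which is positive.

Apply Fact~\ref{flow} to $\sE_0 \defn P(\frg)$, and set $\sV_j \defn C^{-1}(\sE_j)$.
For a curve $f$, let
\[ \sK_{j,f} \defn \ker \big( f^* \sE_j \to f^* \sE_j \otimes f^* \Omega_X^1 \big). \]
Define $a_j$ in the same way as $\delta(\sE_j)$, but using only subsheaves $\sN \subset \sK_{j,f}$.
By boundedness, $a \defn \sup_j a_j$ is finite.

\begin{clm} \label{chain}
We have $p a_j \le \delta(\sV_j) \le \delta(\sE_{j+1}) \le a_{j+1} + (r-1)\tau$.
\end{clm}

\begin{proof}
Let $\sN \subset \sK_{j,f}$.
The gluing maps of Construction~\ref{cartier} act as the identity on $F_C^* \sN \subset f^* F^* \sE_j$.
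So $F_C^* \sN$ embeds into $f^* \sV_j$, which gives the first inequality.
The second holds because $\sE_{j+1}$ is the associated graded of a filtration of $\sV_j$ by subbundles.

For the third, let $\sN \subset f^* \sE_{j+1}$ be invertible.
Apply the Higgs field to $\sN$ as often as possible without getting zero.
This gives a nonzero map
\[ \sN \lto \sK_{j+1,f} \otimes (f^* \Omega_X^1)^{\otimes b} \quad \text{for some $0 \le b \le r - 1$.} \]
The formation of $\sK_{j+1,f}$ commutes with finite covers of $C$, as these are flat.
So the twist of its dual by $a_{j+1} f^* K_X$ is nef.
Hence $\deg \sN \le (a_{j+1} + b\tau) \deg f^* K_X$.
\end{proof}

Taking the supremum over $j$, we get $(p-1)a \le (r-1)\tau$.
The Higgs field of $\sE_0$ vanishes on $\cT_X$, so $\delta(\cT_X) \le a$.
Moreover, $\Omega_X^1 = \bigwedge^{n-1} \cT_X \otimes K_X$ is a subbundle of $\cT_X^{\otimes (n-1)} \otimes K_X$.
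Therefore
\[ \tau \le 1 + (n-1)a \le 1 + \frac{(n-1)(r-1)}{p-1} \, \tau. \]
For $p > 2(n-1)(r-1)$, this gives $\tau \le 2$ and $a \le 1$.
Claim~\ref{chain} now shows that $\delta(\sV_0) \le 2r$.
Since $\sV_0 = R(\frg)$ is self-dual via the Killing form, the proposition follows.
\end{proof}

\section{The bundle of Frobenius liftings} \label{sec amplitude}

We keep Setup~\ref{setup} and fix a Weyl-invariant Euclidean norm on the weights of~$G$.
We first turn Proposition~\ref{nef} into a cohomological statement.

\begin{lem} \label{F-ample}
For every $c_1 > 0$ there is an integer $c > 0$, depending only on $\cD$ and $c_1$, with the following property.
If $p$ is large depending on $c_1$, and $V$ is a finite-dimensional $G$-module whose weights have norm at most $c_1 p$, then
\[ \phi \big( R(V) \otimes K_X^{c'p} \big) \le 0 \quad \text{for all integers $c' \ge c$.} \]
\end{lem}

\begin{proof}
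Let $Z \defn R_G / B \to X$ be the flag bundle.
A weight $\lambda$ of $G$ defines a line bundle $\sL(\lambda)$ on $Z$, and a rational weight defines a $\Q$-divisor class.
Let $\mathfrak q$ be the Lie algebra of a maximal parabolic subgroup containing $B$.
Then $\sL(\det(\frg / \mathfrak q))$ is a quotient of the pull-back of an exterior power of $R(\frg)$, and $\det(\frg / \mathfrak q)$ is a positive multiple of the corresponding fundamental weight.
By Proposition~\ref{nef}, there is therefore a constant $c_0$, depending only on $\cD$, such that
\[ \sL(\lambda) + c_0 \| \lambda \| K_X \quad \text{is nef for every dominant $\lambda$.} \]

Choose an odd integer $b > 0$ such that $b\rho + \lambda$ is strictly dominant whenever $\| \lambda \| \le c_1$, and choose $c > c_0 (c_1 + 2nb \| \rho \|)$.
For $1 \le j \le n$ and a weight $\nu$ of $V$, consider the class
\[ A_{j,\nu} \defn \sL(\nu + bp\rho) \boxtimes \sL(bp\rho)^{\boxtimes (2j-1)} + c'p K_X \]
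on the fibre power $Z^{2j}$ over $X$.
It is relatively ample, and it is the sum of a nef class and the pull-back of an ample class.
Hence it is ample.
Note that $2A_{j,\nu}$ is a line bundle.

Now let $q = p^e$ and $S \defn \nabla \big( (bpq - 1)\rho \big)$.
This is a $G$-module because $bpq - 1$ is even.
By~\cite[II.3.18--19]{Jan03}, it is the tensor product of the Steinberg module $\nabla((pq - 1)\rho)$ with $\nabla((b-1)\rho)^{(e+1)}$.
The module $\nabla((b-1)\rho)$ is simple for large~$p$~\cite[II.5.6]{Jan03}.
So $S$ is simple by Steinberg's theorem, and it is self-dual because its highest weight is a multiple of $\rho$.
We get a $G$-linear surjection $S \otimes S \to k$.
The alternating sum of its applications to consecutive pairs of factors defines a complex
\[ \cdots \lto S^{\otimes 6} \lto S^{\otimes 4} \lto S^{\otimes 2} \lto k \lto 0. \]
This complex is exact, since tensoring with any preimage of $1$ is a contracting homotopy.

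Let $\sF$ be a vector bundle on $X$.
We have $F^{e*} R(V) = R(V^{(e)})$.
Tensor the complex with $V^{(e)}$ and pass to associated bundles.
Since $\dim X = n$, it is enough to show that
\[ \HH^a \big( X, \sF \otimes R(V^{(e)} \otimes S^{\otimes 2j}) \otimes K_X^{c'pq} \big) = 0 \quad \text{for $a > 0$, $1 \le j \le n$ and $e \gg 0$.} \]
By Kempf's theorem, $R(S^{\otimes 2j})$ is the derived direct image of $\sL((bpq - 1)\rho)^{\boxtimes 2j}$, so we may compute on $Z^{2j}$.
There, the first factor provides a filtration of $R(V^{(e)})$ with quotients $\sL(q\nu)$.
Each resulting graded piece is $(2A_{j,\nu})^{\otimes (q-1)/2}$ tensored with a vector bundle that does not depend on $e$.
Serre's vanishing theorem completes the proof.
\end{proof}

We now transfer Proposition~\ref{dual} to $X$.
Resolutions of the diagonal have been used in a similar way by Arapura~\cite{Ara04} and Totaro~\cite{Tot13}.

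\begin{thm} \label{key}
In Setup~\ref{setup}, we have $\phi(\sM_i^*) \le n - \ell$ for all $i$.
Equivalently, for every vector bundle $\sF$ on $X$,
\[ \HH^a(X, \sF \otimes F^{e*} \sM_i) = 0 \quad \text{for $a < \ell$ and $e \gg 0$.} \]
\end{thm}

\begin{proof}
The two statements are equivalent by Serre duality.

Working over $\Z$, we repeatedly twist by a large power of $\sO(1,1)$ and take the kernel of the evaluation map on global sections.
This gives a $G$-equivariant exact sequence on $\cDc \times \cDc$,
\[ 0 \to \sK \to V_{n+2} \otimes \sO(-d_{n+2}, -d_{n+2}) \to \cdots \to V_0 \otimes \sO(-d_0, -d_0) \to \sO_\Delta \to 0, \]
all of whose terms are flat over the second factor.
The $G$-modules $V_j$ and the integers $d_j \ge 0$ depend only on $\cD$.

We choose the remaining constants in the following order.
Let $c_1$ be one more than the largest norm of a root.
Let $c$ be given by Lemma~\ref{F-ample}, and set $m \defn c + \max_j d_j$.
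These numbers depend only on $\cD$, and $p$ is taken large with respect to all of them.

Let $\pi \colon Y \defn R_G / Q \to X$ be the associated $\cDc$-bundle.
The reduction $R \subset R_G$ gives a section $s \colon X \to Y$.
A $Q$-module $V$ defines a bundle $\sL_Y(V)$ on $Y$, with
\[ s^* \sL_Y(V) = R(V) \qquad \text{and} \qquad \mathbf R^b \pi_* \sL_Y(V) = R \big( \HH^b(\cDc, \sL(V)) \big). \]
Twist the above sequence by $R_G$, and restrict it to $Y \times_X s(X) \subset Y \times_X Y$.
By flatness, we get an exact sequence on $Y$,
\[ 0 \to \sR_{n+3} \to \sR_{n+2} \to \cdots \to \sR_0 \to s_* \sO_X \to 0, \]
where $\sR_j = \pi^* \big( R(V_j) \otimes K_X^{-pd_j} \big) \otimes \sL_Y(\chi^{-d_j})$ for $j \le n + 2$.

We tensor this sequence with
\[ \sA \defn \sL_Y \big( (\frm_i^{(1)})^* \otimes \chi^{-m} \big) \otimes \pi^* K_X^{pm}. \]
Since $R(\chi) = K_X^p$, we have $\mathbf R\pi_* (\sA \otimes s_* \sO_X) = F^* \sM_i^*$.
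For $j \le n + 2$, we have
\[ \mathbf R^b \pi_* (\sA \otimes \sR_j) = R(V_j \otimes H_j^b) \otimes K_X^{p(m - d_j)}, \quad \text{where} \quad H_j^b \defn \HH^b \big( \cDc, \sL(\frm_i^{(1)})^*(-m - d_j) \big). \]
By Serre duality and Proposition~\ref{dual}, applied with the twist $m + d_j - 1$, the module $H_j^b$ vanishes for $b > n - \ell$.

By the strong linkage principle~\cite[II.6.13]{Jan03}, the weights of $\HH^b(G/B, \sL(\nu))$ have norm at most $\| \nu + \rho \|$, for any weight $\nu$.
The weights of $(\frm_i^{(1)})^* \otimes \chi^{-m-d_j}$ are at bounded distance from zero or from $p$ times a root.
So for large $p$, the weights of $V_j \otimes H_j^b$ have norm at most $c_1 p$.
As $m - d_j \ge c$, Lemma~\ref{F-ample} applies to each of the above direct images.
Hence
\[ \phi \big( \mathbf R\pi_* (\sA \otimes \sR_j) \big) \le n - \ell \quad \text{for $j \le n + 2$.} \]
For $j = n + 3$ we have the trivial bound $2n$.
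Breaking the resolution into short exact sequences, we conclude that
\[ \phi(\sM_i^*) = \phi(F^* \sM_i^*) \le \max \big( n - \ell, \, 2n - (n+3) \big) = n - \ell. \qedhere \]
\end{proof}

\section{Proof of Theorems~\ref{main}, \ref{vanishing} and~\ref{key intro}}

We first explain how to reduce to Setup~\ref{setup}.
Let $(P, \theta)$ be admissible, and let $X'$ be a connected component of $P / K^\circ$.
Then $X' \to X$ is an \'etale Galois cover, and its degree is prime to $p$ if $p$ is large.
The cover lifts to $W_2$, and the pull-back of $P$ reduces to $K^\circ$.
It is still admissible, because the maximal destabilizing Higgs subsheaf is Galois invariant.
Finally, the trace shows that pull-back to $X'$ is injective on the cohomology of any vector bundle.

Vanishing statements may therefore be checked on $X'$.
In particular, Theorem~\ref{key intro} follows from Theorem~\ref{key}.
The next result contains Theorem~\ref{vanishing}.

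\begin{prp} \label{obstructions}
Let $X$ be as in Theorem~\ref{vanishing}.
Then $\HH^a(X, \cT_X) = 0$ for $a < \ell$.
If $\ell = 3$, then also $\HH^1 \big( X, \sEnd(\cT_X) / P(\frk) \big) = 0$.
\end{prp}

\begin{proof}
We may work in Setup~\ref{setup}.
Apply $F^{e*}$ to~\eqref{M sequence} and tensor with $\Omega_X^b$.
By Theorem~\ref{key}, the connecting map
\[ \HH^{a-1}(X, \Omega_X^b) \lto \HH^a \big( X, \Omega_X^b \otimes F^{(e+1)*} \cT_i \big) \]
is surjective for $a < \ell$ and $e \gg 0$.
Together with Fact~\ref{DI}, this gives
\[ s_d(\cT_i) \le s_d \big( F^{(e+1)*} \cT_i \big) \le s_{d-1}(\sO_X) \quad \text{for $d < \ell$.} \]
For $d = 0$, we get $h^0(\cT_i) = 0$.
For $d = 1$, we get $h^1(\cT_i) + h^0(\Omega_X^1 \otimes \cT_i) \le 1$.
The projection $\pi_i \colon \cT_X \to \cT_i$ is a nonzero section of $\Omega_X^1 \otimes \cT_i$, so $h^1(\cT_i) = 0$.

Now let $\ell = 3$.
For $d = 2$, we get
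\begin{equation} \label{count}
h^2(\cT_i) + h^1(\Omega_X^1 \otimes \cT_i) + h^0(\Omega_X^2 \otimes \cT_i) \le h^1(\sO_X) + h^0(\Omega_X^1).
\end{equation}
Since $p > n$, the trace splits the inclusion $\sO_X \cdot \pi_i \subset \Omega_X^1 \otimes \cT_i$.
So $h^1(\Omega_X^1 \otimes \cT_i) \ge h^1(\sO_X)$.
Since $\rk \cT_i \ge 2$, the map $\eta \mapsto \eta \wedge \pi_i$ embeds $\Omega_X^1$ into $\Omega_X^2 \otimes \cT_i$.
So $h^0(\Omega_X^2 \otimes \cT_i) \ge h^0(\Omega_X^1)$.
Comparing with~\eqref{count}, we find that
\[ \HH^2(X, \cT_i) = 0 \qquad \text{and} \qquad \HH^1(X, \Omega_X^1 \otimes \cT_i) = \HH^1(X, \sO_X) \cdot \pi_i. \]
Each $\pi_i$ is a section of $P(\frk)$, namely $-h_i$.
Hence the map
\[ \HH^1 \big( X, \sEnd(\cT_X) \big) \lto \HH^1 \big( X, \sEnd(\cT_X) / P(\frk) \big) \]
is zero.
It is also surjective by~\ref{spread.2}, so its target vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
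We have $\HH^a(X, \cT_X) = 0$ for $a \le 2$.
So there is a compatible system of smooth liftings $X_j$ over $W / p^j$, unique up to unique isomorphism.
The relative canonical bundles lift the ample bundle $K_X$.
By Grothendieck's existence theorem~\cite[5.4.1 and 5.4.5]{EGA3}, the system comes from a smooth projective $W$-scheme $\cX$, again unique up to unique isomorphism.

The uniformizing system is a section over $X$ of the smooth affine morphism $\mathrm{Fr}(\cX / W) / K \to \cX$.
Along this section, the relative tangent bundle is $\sEnd(\cT_X) / P(\frk)$.
The obstruction to extending the section from $X_j$ to $X_{j+1}$ lies in the first cohomology of this bundle, which vanishes by Proposition~\ref{obstructions}.
We obtain compatible sections over all $X_j$, and they come from a section over $\cX$~\cite[5.4.1]{EGA3}.

Thus $(P, \theta)$ extends to $\cX$.
Ampleness is open and intersection numbers are constant in smooth projective families.
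So the geometric generic fibre satisfies the conditions of Fact~\ref{simpson}, and it is uniformized by $\cD$.
\end{proof}

\section{Proof of Theorems~\ref{ball}, \ref{general} and~\ref{tube}}

For the converse implications, we must show that a uniformizing system cannot degenerate on the special fibre.
We use the instability flag, following Bogomolov and Ramanan--Ramanathan~\cite{RR84}.

\begin{prp} \label{specialization}
Let $p$ be large, and let $X$ be a good reduction of a quotient of $\cD$ with $K_X$ ample and $\cT_X$ stable.
Then $X$ carries an admissible uniformizing system for $\cD$.
\end{prp}

\begin{proof}
Recall the stratification of the nullcone of $\Sigma$ over $\Q$, from~\cite{Hes79} and~\cite[\S\S 12--13]{Kir84}.
The nullcone is cut out by finitely many homogeneous invariants $f_1, \dots, f_t$ of positive degree.
The complement of zero in it is a finite disjoint union of locally closed strata, each isomorphic to some $\GL(\fru) \times_{Q_\lambda} Y_\lambda$.
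Here $\lambda$ is a non-trivial cocharacter of $\mathrm{SL}(\fru)$, and $Q_\lambda$ is the stabilizer of the filtration $\fru^{\ge a}$ by $\lambda$-weights.
The set $Y_\lambda$ is open in $\Sigma^{\ge w}$ for some $w > 0$.
It is the locus where finitely many polynomials on $\Sigma^{\ge w} / \Sigma^{> w}$ do not all vanish.
Each of these polynomials is $Q_\lambda$-semi-invariant, with character a positive multiple of $\prod_a \det(\operatorname{gr}^a \fru)^a$.
These data spread out to $\Z[1/N]$ after enlarging $N$, so the description remains valid for large $p$.

Let $\cX$ be the given lifting of $X$.
Replace $W$ by the ring of integers of a finite extension of its fraction field, with uniformizer $\varpi$.
This does not change the special fibre.
By Fact~\ref{simpson}, we may then assume that the generic fibre carries a uniformizing system satisfying the Chern class equality.
We view it as a section $\sigma$ of $\Sigma(\cT_\cX)$ over the generic fibre.
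Let $b \ge 0$ be minimal such that $\varpi^b \sigma$ extends to $\cX$.

Suppose that $b > 0$.
Then $\sigma_0 \defn (\varpi^b \sigma)|_X$ is nonzero.
Since $\sigma$ takes values in the orbit $\GL(\fru)/K$, each $f_j(\sigma)$ is a constant in $\Z[1/N]$.
Hence $f_j(\sigma_0) = 0$, and the generic value of $\sigma_0$ lies in one of the strata.

This gives a reduction of $\cT_X$ to $Q_\lambda$ at the generic point, that is, a filtration by saturated subsheaves $\cT^{\ge a}$.
Outside a subset of codimension two these are subbundles, and $\sigma_0$ is a section of the bundle associated with $\Sigma^{\ge w}$.
One of the semi-invariants then gives a nonzero section of a positive power of $\bigotimes_a \det(\operatorname{gr}^a \cT_X)^a$.
But since the weights of $\lambda$ add up to zero, this line bundle has degree
\[ \sum_a \Big( \deg \cT^{\ge a} - \frac{\rk \cT^{\ge a}}n \deg \cT_X \Big), \]
which is negative by stability.
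This is a contradiction.

So $b = 0$, and $\sigma$ extends to $\cX$.
It still takes values in the closed subscheme $\mathrm{Fr}(\cX)/K$.
Its restriction to $X$ is a uniformizing system satisfying the Chern class equality, and this system is admissible by Lemma~\ref{stability}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ball}]
``\ref{ball.1} $\Rightarrow$ \ref{ball.2}'':
The equality holds for ball quotients, and Chern numbers are constant in smooth projective families.

``\ref{ball.2} $\Rightarrow$ \ref{ball.1}'':
For the ball we have $K = \GL(\fru)$, so the frame bundle is a uniformizing system.
Here $P(\frg)$ is the bundle of trace-free endomorphisms of $\sO_X \oplus \cT_X$, whose second Chern class is $2(n+1) c_2(X) - n c_1(X)^2$.
Now apply Lemma~\ref{stability} and Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Under either condition $X$ lifts to $W_2$, so $\cT_X$ is stable by assumption or by Lemma~\ref{stability}.
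The implication ``\ref{general.1} $\Rightarrow$ \ref{general.2}'' is Proposition~\ref{specialization}.
The converse follows from Lemma~\ref{stability} and Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tube}]
We show that~\ref{tube.2} is equivalent to~\ref{general.2}.

Over $\C$, the space $\fru$ is a simple Jordan algebra with structure group $K$, and $\ad(x)^2$ is its quadratic representation up to a scalar.
So $\psi_\cD$ is a nonzero multiple of a power of the generic norm~\cite{Sat80, FK94}.
Inversion in the Jordan algebra is the gradient of the logarithm of the norm.
Hence a linear map that preserves the norm up to a scalar belongs to the structure group.
As $\psi_\cD$ is visibly $K$-invariant, its stabilizer is exactly $K$.
For large $p$, this remains true scheme-theoretically.
Since $X$ is reduced, a slope zero tensor of type $\cD$ is then the same as a section of $\mathrm{Fr}(X)/K$.

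It remains to compare the Chern class conditions.
The centre of $\frk$ is one-dimensional.
The algebra $[\frk, \frk]$ is simple, except for the domains of square matrices, where its two simple factors are exchanged by $K$.
So the $K$-invariant quadratic forms on $\frk$ form a two-dimensional space, spanned by $\operatorname{tr}_\fru(x)^2$ and $\operatorname{tr}_\fru(x^2)$.
Expanding the Killing form of $\frg$ in this basis gives a universal identity of rational Chern classes
\[ c_2 \big( P(\frg) \big) = a \, c_2 \big( P(\fru) \big) - b \, c_1 \big( P(\fru) \big)^2. \]
Here $a \ne 0$, because the Killing form does not vanish on $[\frk, \frk]$.
For the principal bundle $G/U \to \cDc$, we have $P(\fru) = \Omega^1_{\cDc}$, and $P(\frg)$ is the associated graded of a trivial bundle.
So $b/a$ is the ratio $c_2 c_1^{n-2} / c_1^n$ of $\cDc$, and the two conditions agree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rigidity}]
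By smooth proper base change, the special fibre $X$ has $b_2 = 1$, so $\rho(X) = 1$.
The degree of $K_X$ with respect to a polarization of $\cX$ is positive, as it is on the generic fibre.
Hence $K_X$ is ample, and $\cT_X$ is stable by Lemma~\ref{stability}.
Proposition~\ref{specialization} and Theorem~\ref{vanishing} give $\HH^0(X, \cT_X) = \HH^1(X, \cT_X) = 0$.
So the given isomorphism lifts uniquely modulo every power of $p$, and therefore to $W$~\cite[5.4.1]{EGA3}.
\end{proof}

\end{document}
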